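\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\MI}{\mathsf I}
\newcommand{\HH}{\mathsf H}
\newcommand{\hh}{\mathsf h}
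\newcommand{\sN}{s_{\mathrm N}}
\newcommand{\sA}{s_{\mathrm A}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimB}{\dim_{\mathrm B}}
\newcommand{\udimB}{\overline{\dim}_{\mathrm B}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\pr}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\law}{law}

\begin{document}

\title[The Levitt--Yoccoz gaskets in every dimension]{The Levitt--Yoccoz gaskets in every dimension:\\ Hausdorff dimension, affinity exponent\\ and Furstenberg measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $d$-dimensional Levitt--Yoccoz (or Rauzy) gasket $\cG^d\subset\RP^d$ is the limit set of a semigroup $\Gamma^{(d)}\subset SL_{d+1}(\Z)$ with unipotent generators.
We prove that, for every $d\ge2$, the Hausdorff and box dimensions of $\cG^d$ both equal the affinity exponent of $\Gamma^{(d)}$. This was known only for $d=2$.
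It follows that $\frac d{d+1}\sN\le\dimH\cG^d\le\sN$, where $\sN$ is the exponent of the Markoff--Hurwitz equation in $d+2$ variables; the first inequality was conjectured by De Leo.
We raise the lower bound for $\dimH\cG^3$ from $1.6853$ to $2.116$, and we find the first two terms of $\dimH\cG^d$ as $d\to\infty$.
The main step is a general theorem: the Furstenberg measure on $\RP^d$ of any finitely supported Zariski dense random walk on $SL_{d+1}(\R)$ has the dimension predicted by its Furstenberg entropy and its Lyapunov exponents. No separation condition is needed.
\end{abstract}

\maketitle

\section{Introduction}

The \textbf{Levitt--Yoccoz gasket}, also known as the Rauzy gasket, arises in percolation, in symbolic dynamics and in Novikov's problem on plane sections of periodic surfaces; its history is told by De Leo in~\cite{DL26}. It is the first member of a family with one gasket in each dimension \cite{KM95,DL08,AS13}. In this article we prove a formula for the Hausdorff dimension of all of them.

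\subsection*{The gaskets}
Let $d\ge2$ and $n=d+1$. Let $e_1,\dots,e_n$ be the canonical basis of $\R^n$, let $\one=e_1+\dots+e_n$, and denote transposition by a star. The matrices
\[
  A_j=\id+(\one-e_j)e_j^*,\qquad j=1,\dots,n,
\]
generate a semigroup $\Gamma^{(d)}\subset SL_n(\Z)$. For a multiindex $I=i_1\cdots i_k$ put $A_I=A_{i_1}\cdots A_{i_k}$, and let $\psi_I$ be the projective map induced by $A_I$. In the chart $\pr x=x/\one^*x$ it reads $\psi_I(x)=\pr{A_Ix}$. These maps send the simplex $\cT$ with vertices $\pr{\one-e_j}$ into itself, and the \textbf{$d$-dimensional Levitt--Yoccoz gasket} is
\[
  \cG^d=\bigcap_{k\ge0}\ \bigcup_{\abs I=k}\psi_I(\cT).
\]
The maps $\psi_j$ are not conformal, and each has a parabolic fixed point on $\cG^d$.

\subsection*{Two exponents}
Let $\sigma_1(A)\ge\dots\ge\sigma_n(A)$ be the singular values of $A\in SL_n(\R)$, and let $\norm A=\sigma_1(A)$. Throughout, a number $s\in(0,d]$ is written $s=\kappa+\tau$, with $\kappa$ an integer and $0<\tau\le1$. The projective version of Falconer's singular value function~\cite{Fal88} is
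\begin{equation}\label{eq:phi}
  \varphi^s(A)=\frac{\sigma_2}{\sigma_1}\cdots\frac{\sigma_{\kappa+1}}{\sigma_1}\Bigl(\frac{\sigma_{\kappa+2}}{\sigma_1}\Bigr)^{\tau}
  =\frac{\norm{\wedge^{\kappa+1}A}^{1-\tau}\,\norm{\wedge^{\kappa+2}A}^{\tau}}{\norm A^{1+s}} .
\end{equation}
The \textbf{affinity exponent} and the \textbf{norm exponent} of a finitely generated semigroup are
\[
  \sA=\inf\Bigl\{s\in(0,d]:\ \sum_I\varphi^s(A_I)<\infty\Bigr\},\qquad
  \sN=\inf\Bigl\{t:\ \sum_I\norm{A_I}^{-t}<\infty\Bigr\},
\]
with $\sA=d$ if the first set is empty. The number $\sN(\Gamma^{(d)})$ is the exponent that governs the count of the integer solutions of the Markoff--Hurwitz equation in $d+2$ variables \cite{Bar98,GMR19}; see \cite[\S10]{DL26}.

\subsection*{Main result 1: dimension of the gaskets}

\begin{restatable}{theorem}{thmmain}\label{thm:main}
For every $d\ge2$ the box dimension of $\cG^d$ exists, and
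\[
  \dimH\cG^d=\dimB\cG^d=\sA(\Gamma^{(d)}).
\]
\end{restatable}

For $d=2$ the formula for the Hausdorff dimension is due to Jiao, Li, Pan and Xu \cite{JLPX,LPX} and, independently, to Jurga~\cite{Jur26}; for the box dimension see \cite{Sew23,DL26}. It is the basis of the estimate $1.6853<\dimH\cG^2<1.6854$ of~\cite[Thm.~2]{DL26}. For $d=3$, both the formula and the existence of the box dimension are left open in \cite[\S11]{DL26}. Numerical experiments reported there give $2.26$ for the affinity exponent and $2.21$ for the box dimension. By Theorem~\ref{thm:main}, these are two estimates of the same number.

\subsection*{Main result 2: bounds for the dimension}

\begin{restatable}{theorem}{thmbounds}\label{thm:bounds}
Let $d\ge2$ and $\sN=\sN(\Gamma^{(d)})$. Then:
\begin{enumerate}
\item[(i)] $\frac d{d+1}\,\sN\le\dimH\cG^d\le\min\bigl\{\sN,\ \frac12(d-1+\sN)\bigr\}$;
\item[(ii)] $\dimH\cG^3\ge2.116$ and $\dimH\cG^4>2.4$;
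\item[(iii)] as $d\to\infty$,
\[
  \dimH\cG^d=\log_2d+\frac{d^{-\log_2(3/2)}}{\log2}+O\bigl(d^{-\log_2(7/4)}\bigr).
\]
\end{enumerate}
\end{restatable}

For $d=2$, item (i) is \cite[Thm.~4]{DL26}. Its lower bound proves, for all the gaskets, the inequality $(d+1)\dimH\ge d\,\sN$ conjectured in~\cite{DL15}. For $d\le4$ the exponent $\sN$ has been computed to many digits in~\cite{DL26b}.

The following was known for $d\ge3$. The gasket has zero volume~\cite{KM95}, and $\dimH\cG^d<d$~\cite{Fou20}. In dimension three, $1.6853<\dimH\cG^3\le1+\frac12\sN\le2.3885$ \cite[Thm.~8]{DL26}, where the lower bound comes from a face of $\cT$. Item (ii) confirms the suggestion of~\cite{DL08} that $\dimH\cG^3>2$. It relies on computer-assisted inequalities from~\cite{DL26}, which are not used anywhere else. We do not improve the digits of $\dimH\cG^2$ or the numerical upper bound for $\dimH\cG^3$.

\subsection*{Main result 3: dimension of Furstenberg measures}
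Let $\mu$ be a finitely supported probability measure on $SL_n(\R)$. We call it \textbf{Zariski dense} if its support generates a Zariski dense semigroup. Then its Lyapunov exponents $\lambda_1>\dots>\lambda_n$ are distinct, and it has a unique stationary probability measure $\nu$ on $\RP^d$, the \textbf{Furstenberg measure}, which is exact dimensional~\cite{Rap21}. The \textbf{Furstenberg entropy} $h(\mu)$ is the mutual information between $g$ and $gX$, where $g$ and $X$ are independent with laws $\mu$ and $\nu$. Put $\chi_\mu(0)=0$ and
\[
  \chi_\mu(s)=\sum_{i=2}^{\kappa+1}(\lambda_1-\lambda_i)+\tau\,(\lambda_1-\lambda_{\kappa+2}).
\]
This function is continuous and strictly increasing on $[0,d]$.

\begin{restatable}{theorem}{thmfurst}\label{thm:furst}
Let $\mu$ be a finitely supported, Zariski dense probability measure on $SL_{d+1}(\R)$, and let $\nu$ be its Furstenberg measure. Then $\dim\nu$ is the solution $s$ of $\chi_\mu(s)=h(\mu)$.
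\end{restatable}

For $d=2$ and under exponential separation this was proved by Li, Pan and Xu~\cite{LPX}; see also~\cite{Jur26}. To our knowledge it is new for every $d\ge3$. The analogous statement for self-affine measures was proved, under separation conditions, by B\'ar\'any, Hochman and Rapaport in $\R^2$~\cite{BHR} and by Rapaport in $\R^3$~\cite{Rap24}. Li, Pan and Zhang~\cite{LPZ} recently proved it in every dimension and without separation. Their theorem, the closest to ours, concerns affine maps and does not apply to the gaskets, since $\Gamma^{(d)}$ preserves no hyperplane.

The Ledrappier--Young formula of~\cite{Rap21} writes $\dim\nu$ as a sum of partial dimensions $\gamma_m\in[0,1]$, attached to a random flag of projections. We prove that $\gamma_{m+1}>0$ forces $\gamma_m=1$. A coarse description of a random point has finite entropy, so at most scales a closer look at a projection of the point reveals almost nothing new about that description. Now tilt the projection by an angle comparable to the scale. This translates the different parts of a fibre by different amounts. If a closer look reveals nothing for either projection, then the projected measure is nearly invariant under small translations, and this gives $\gamma_m=1$.

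The idea of gaining dimension from the fibres by comparing nearby projections is due to Wu~\cite{Wu25}. It was brought to iterated function systems by Li, Pan, Tong and Xu~\cite{LPTX} and in~\cite{LPZ}, where the nearby projections also come from a self-coupling of the random flag. The proof in~\cite{LPZ} uses Wu's entropy increase theorem and a structure theorem for the measure in thin slabs. Ours uses neither. It rests on elementary properties of Gaussian noise, and on the dimensions of the projections and slices of the measure, with no further reference to its dynamics (Proposition~\ref{prop:proj}).

\subsection*{Main result 4: positive matrices}
The proof of Theorem~\ref{thm:main} also covers uniformly contracting systems. Let $\Delta$ be the simplex with vertices $e_1,\dots,e_n$. Given matrices $A_1,\dots,A_r\in SL_n(\R)$, we call a non-empty compact set $K\subset\RP^d$ \textbf{separated} if $\psi_i(K)\subset K$ for all $i$ and if, for $i\ne j$, the set $\psi_i(K)\cap\psi_j(K)$ lies in a finite union of hyperplanes.

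\begin{restatable}{theorem}{thmpos}\label{thm:pos}
Let $A_1,\dots,A_r\in SL_{d+1}(\R)$ have positive entries and generate a Zariski dense semigroup. If the limit set $K=\bigcap_k\bigcup_{\abs I=k}\psi_I(\Delta)$ is separated, then
\[
  \dimH K=\dimB K=\sA\ \ge\ \min\Bigl\{d,\ \frac d{d+1}\,\sN\Bigr\}.
\]
\end{restatable}

The limit set is separated, for instance, if the $\psi_i(K)$ are disjoint, or if the $\psi_i(\Delta)$ have disjoint interiors. A carpet described in~\cite{DL26b} shows that the conjecture of~\cite{DL15} fails without some irreducibility.

\subsection*{Organization}
Section~\ref{sec:semi} collects the properties of $\Gamma^{(d)}$ that we need, and Section~\ref{sec:upper} proves $\udimB\cG^d\le\sA$. Section~\ref{sec:flags} recalls the Ledrappier--Young formula and constructs pairs of nearby flags. Section~\ref{sec:proj} proves Theorem~\ref{thm:furst}. Section~\ref{sec:lower} approximates $\sA$ by dimensions of Furstenberg measures and proves Theorems~\ref{thm:main} and~\ref{thm:pos}. Section~\ref{sec:bounds} proves Theorem~\ref{thm:bounds}. Unless we say otherwise, the constants $c,C>0$ may depend on $d$ and change from line to line.

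\section{Cylinders and the semigroup}\label{sec:semi}

In this section we prove five elementary facts about $\Gamma^{(d)}$. The first three adapt arguments of \cite[\S\S4, 8, 11]{DL26}.

Let $v_j=\one-e_j$. These vectors form a basis of $\R^n$, the points $p_j=v_j/d$ are the vertices of $\cT$, and
\begin{equation}\label{eq:tree}
  A_jv_j=v_j,\qquad A_jv_l=v_l+v_j\quad(l\ne j).
\end{equation}
We write $\cT_I=\psi_I(\cT)$ for the \textbf{cylinder} of $I$, and $j^k$ for the \textbf{run} $j\cdots j$ of length $k$. The symbol $\abs\cdot$ denotes the Euclidean norm, and $\norm\cdot_1$ the entrywise $\ell^1$ norm. Thus $\norm{A_I}_1=\one^*A_I\one$ and $\norm{A_I}\le\norm{A_I}_1\le n\norm{A_I}$. Since $A_I\ge\id$ entrywise, $\norm{A_{Ij}}_1\ge\norm{A_I}_1+d$. So only finitely many multiindices have norm below a given bound.

\begin{lemma}\label{lem:semi}
\begin{enumerate}
\item[(i)] $\cT_{j^k}$ is the image of $\cT$ under the homothety with centre $p_j$ and ratio $1/(k+1)$. In particular, for $l\ne j$, the only common point of $\cT_j$ and $\cT_l$ is $\frac12(p_j+p_l)$, and $x_l\ge\frac1{2d}$ on $\cT_j$.
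\item[(ii)] If $I$ does not end with $j$, then $\norm{A_Ix}_1\ge c\norm{A_I}$ for all $x\in\cT_j$.
\item[(iii)] $\sigma_2(A_I)\le C$ for all $I$.
\item[(iv)] If $J$ and $J'$ end with $12$, and $J$ is a proper prefix of $J'$, then $\norm{A_{J'}}_1\ge2\norm{A_J}_1$.
\item[(v)] $\Gamma^{(d)}$ is Zariski dense in $SL_n(\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By~\eqref{eq:tree}, $\psi_j^k$ fixes $p_j$ and maps $p_l$ to $(p_l+kp_j)/(k+1)$.

(ii) This is clear if $I$ is empty. If $I=I'l$, the $l$-th column of $A_I$ is the sum of all the columns of $A_{I'}$, and the other columns are those of $A_{I'}$. So the $l$-th column sum of $A_I$ is at least $\norm{A_I}_1/n$. Now use $x_l\ge\frac1{2d}$.

(iii) Let $a_l=A_Iv_l$, so that the $\pr{a_l}$ are the vertices of $\cT_I$, and let $m_I=\max_l\norm{a_l}_1$. Put $b=\max_{l\ne j}\norm{a_l}_1$. By~\eqref{eq:tree}, $m_{Ij}=b+\norm{a_j}_1$, and $\cT_{Ij}$ lies in the image of $\cT_I$ under the homothety with centre $\pr{a_j}$ and ratio $b/m_{Ij}$. Hence $m_{Ij}\diam\cT_{Ij}\le m_I\diam\cT_I$, and so $\diam\cT_I\le C/m_I$. It follows that
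\[
  \abs{a_i\wedge a_l}\le m_I^2\,\abs{\pr{a_i}\wedge(\pr{a_l}-\pr{a_i})}\le m_I^2\diam\cT_I\le C\sigma_1(A_I).
\]
Since the $v_i\wedge v_l$ span $\wedge^2\R^n$, we get $\sigma_1\sigma_2=\norm{\wedge^2A_I}\le C\sigma_1$.

(iv) Two occurrences of $12$ cannot overlap, so $J'=JI12$ for some $I$. Now $A_I\ge\id$ and $A_1A_2\one=(2,3,4,\dots,4)\ge2\cdot\one$.

(v) The Zariski closure of a subsemigroup of $SL_n(\R)$ is a group. The matrices $E_{ij}=v_ie_j^*$ form a basis of the space of all matrices, and $E_{ij}E_{kl}=(1-\delta_{jk})E_{il}$. Since $A_j^k=\id+kE_{jj}$, the Lie algebra of the closure contains every $E_{jj}$. For distinct $i,j,k$ it therefore contains
\[
  [E_{ii},E_{jj}]=E_{ij}-E_{ji}\qquad\text{and}\qquad[E_{kk},E_{ij}-E_{ji}]=(E_{jk}+E_{kj})-(E_{ik}+E_{ki}).
\]
These elements span a space of dimension $n+\binom n2+\binom n2-1=n^2-1$.
\end{proof}

\section{The affinity exponent and the shape of the cylinders}\label{sec:upper}

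In this section we bound the upper box dimension by a covering argument. The shape of a cylinder that ends with a long run is not given by the singular values of its matrix, so we work with the cylinders themselves.

Let $B$ be a convex body in the hyperplane $\{\one^*x=1\}$, and let $w_1(B)\ge\dots\ge w_d(B)$ be the semi-axes of its John ellipsoid. Put $V_0(B)=1$, and let $V_l(B)$ be the maximum of $\abs{(x_1-x_0)\wedge\dots\wedge(x_l-x_0)}$ over all points $x_0,\dots,x_l\in B$. The body lies between its John ellipsoid and the dilate of it by the factor $d$. Hence $V_l(B)\asymp w_1\cdots w_l$, and $B$ can be covered by $C\prod_l\max(1,w_l/\varepsilon)$ balls of radius $\varepsilon$. We set
\[
  \Phi^s(B)=w_1\cdots w_\kappa\,w_{\kappa+1}^\tau\ \asymp\ V_\kappa(B)^{1-\tau}\,V_{\kappa+1}(B)^\tau .
\]

\begin{lemma}\label{lem:cover}
Let $B_I$ be convex bodies, indexed by the multiindices in a finite alphabet, with $B_{Ij}\subset B_I$. If $\sum_I\Phi^s(B_I)<\infty$, then $K=\bigcap_k\bigcup_{\abs I=k}B_I$ satisfies $\udimB K\le s$.
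\end{lemma}

\begin{proof}
Let $0<\varepsilon<w_{\kappa+1}(B_\emptyset)$. Only finitely many $I$ have $w_{\kappa+1}(B_I)>\varepsilon$. So $K$ is covered by the bodies $B_{Ij}$ with $w_{\kappa+1}(B_{Ij})\le\varepsilon<w_{\kappa+1}(B_I)$. The number of balls of radius $\varepsilon$ needed to cover such a body is at most
\[
  C\max_{0\le l\le\kappa}\varepsilon^{-l}V_l(B_{Ij})\le C\max_{0\le l\le\kappa}\varepsilon^{-l}V_l(B_I)\le C'\varepsilon^{-s}\Phi^s(B_I).
\]
Summing over $I$ and $j$, we cover $K$ by $O(\varepsilon^{-s})$ balls.
\end{proof}

\begin{lemma}\label{lem:shape}
Let $A\in SL_n(\R)$ be non-negative, and let $B\subset\Delta$ be a convex body on which $\norm{Ax}_1\ge c\norm A$. Then $B'=\{\pr{Ax}:x\in B\}$ satisfies $\Phi^s(B')\le C\varphi^s(A)(\diam B)^s$, where $C$ depends only on $c$ and $d$.
\end{lemma}

\begin{proof}
The hyperplane $\{\one^*x=1\}$ is at distance $n^{-1/2}$ from the origin. So, for $x_0,\dots,x_l\in B$ and $y_i=\pr{Ax_i}$,
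\[
  \abs{(y_1-y_0)\wedge\dots\wedge(y_l-y_0)}\le\sqrt n\,\abs{y_0\wedge\dots\wedge y_l}\le\sqrt n\,\frac{\norm{\wedge^{l+1}A}}{(c\norm A)^{l+1}}\,\abs{x_0\wedge\dots\wedge x_l}.
\]
The last factor is at most $(\diam B)^l$. Take $l=\kappa$ and $l=\kappa+1$, and use~\eqref{eq:phi}.
\end{proof}

\begin{proposition}\label{prop:upper}
$\udimB\cG^d\le\sA(\Gamma^{(d)})$.
\end{proposition}

\begin{proof}
The matrix $A_1^k$ fixes a hyperplane pointwise, so $\sigma_2(A_1^k)\ge1$ and $\varphi^1(A_1^k)\ge c/k$. Hence $\sA\ge1$. We may assume $\sA<d$; let $\sA<s\le d$. Every non-empty multiindex is uniquely of the form $Ij^k$, where $I$ does not end with $j$. By Lemma~\ref{lem:semi}(i),(ii) and Lemma~\ref{lem:shape}, $\Phi^s(\cT_{Ij^k})\le C\varphi^s(A_I)k^{-s}$. Since $s>\sA\ge1$, this is summable over $I$, $j$ and $k$. Now apply Lemma~\ref{lem:cover}.
\end{proof}

\section{Random walks and nearby flags}\label{sec:flags}

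In this section and in the next, $\mu$ is a finitely supported, Zariski dense probability measure on $SL_n(\R)$. Its image $\mu^*$ under transposition is also Zariski dense. We use two known results.

\begin{lettertheorem}[Furstenberg, Guivarc'h--Raugi, Goldsheid--Margulis; see {\cite[Thm.~10.9]{BQ}} and {\cite[Prop.~III.2.3, Thm.~III.3.1]{BL}}]\label{thm:A}
If $g_1,g_2,\dots$ are independent with law $\mu$, then $\frac1k\log\sigma_i(g_1\cdots g_k)\to\lambda_i$ almost surely and in mean, and $\lambda_1>\dots>\lambda_n$. There is a unique $\mu$-stationary probability measure $\nu$ on $\RP^d$. For $1\le l\le d$, every $\mu$-stationary probability measure on the projective space of $\wedge^l\R^n$ gives mass zero to every hyperplane.
\end{lettertheorem}

A \textbf{flag} is a chain $U=(U_1\subset\dots\subset U_n)$ of subspaces of $\R^n$ with $\dim U_m=m$. An orthonormal basis $(u_i)$ is \textbf{adapted} to $U$ if $u_1,\dots,u_m$ span $U_m$ for every $m$; it is unique up to signs. We denote by $\pi_{U_m}$ the projective map induced by the orthogonal projection onto $U_m$. A measure $\omega$ \textbf{has exact dimension} $\alpha$ if $\log\omega(B(x,r))/\log r\to\alpha$ as $r\to0$, for $\omega$-almost every $x$.

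\begin{lettertheorem}[Rapaport~{\cite[Thm.~1.3 and Remark~1.2]{Rap21}}]\label{thm:B}
Let $X$ have law $\nu$. There are a $\mu^*$-stationary probability measure $\eta$ on the space of flags and numbers $\gamma_2,\dots,\gamma_n\in[0,1]$ such that
\[
  \dim\nu=\sum_{m=2}^n\gamma_m,\qquad h(\mu)=\sum_{m=2}^n\gamma_m(\lambda_1-\lambda_m).
\]
Moreover, for $\eta$-almost every $U$ and $2\le m\le n$, the law of $\pi_{U_m}X$ has exact dimension $\gamma_2+\dots+\gamma_m$, and its conditional law given $\pi_{U_{m-1}}X$ almost surely has exact dimension $\gamma_m$.
\end{lettertheorem}

In the notation of~\cite{Rap21}, $U_m=(V_\omega^{m-1})^\perp$, $\gamma_m=(\mathrm H_{m-2}-\mathrm H_{m-1})/(\lambda_1-\lambda_m)$ and $h(\mu)=\mathrm H_0-\mathrm H_{n-1}$.

The next lemma produces two flags with law $\eta$ whose $m$-th spaces are at a prescribed small distance. Up to a much smaller error, one space is obtained from the other by tilting $u_m$ towards $u_{m+1}$.

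\begin{lemma}[nearby flags]\label{lem:coupling}
Let $\eta$ be a $\mu^*$-stationary probability measure on the space of flags, and let $1\le m\le d$. There is $\theta\in(0,\frac12]$ with the following property. For every $\varepsilon>0$ there is $C_0\ge1$ such that, for all large $\beta$, there is a random pair of flags $U,U'$, each with law $\eta$, which with probability at least $1-\varepsilon$ have adapted bases whose scalar products $M_{ij}=u'_i\cdot u_j$ satisfy:
\begin{enumerate}
\item[(i)] $\abs{M_{ij}-\delta_{ij}}\le e^{-\theta\beta}$ for all $i,j$;
\item[(ii)] $C_0^{-1}e^{-\beta}\le\abs{M_{m,m+1}}\le C_0e^{-\beta}$;
\item[(iii)] $\abs{M_{ij}}\le e^{-(1+\theta)\beta}$ if $i\le m<j$ and $(i,j)\ne(m,m+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_1,g_2,\dots$ be independent with law $\mu^*$, which has the same Lyapunov exponents as $\mu$. Let $G$ be the first of the products $g_1\cdots g_k$ for which $\sigma_{m+1}/\sigma_m\le e^{-\beta}$. Write $\sigma_i=\sigma_i(G)$ and
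\[
  \rho=\frac{\sigma_{m+1}}{\sigma_m},\qquad\rho_*=\max_i\frac{\sigma_{i+1}}{\sigma_i},\qquad\theta=\frac{\min_i(\lambda_i-\lambda_{i+1})}{2(\lambda_m-\lambda_{m+1})}.
\]
Since $\mu$ has finite support, $c\,e^{-\beta}\le\rho\le e^{-\beta}$ with $c=c(\mu)>0$. By Theorem~\ref{thm:A}, $\beta^{-1}\log\rho_*\to-2\theta$ almost surely as $\beta\to\infty$. So, for large $\beta$, we have $\rho_*\le e^{-3\theta\beta/2}$ with probability at least $1-\varepsilon/2$.

Let $W,W'$ be flags with law $\eta$, independent of each other and of the $g_i$. Put $U=GW$ and $U'=GW'$. For a bounded Borel function $f$, the sequence $\int f(g_1\cdots g_kW)\,d\eta(W)$ is a bounded martingale, because $\eta$ is stationary. By optional stopping, $U$ and $U'$ have law $\eta$.

Write $G=k_1\Sigma k_2$, measurably, with $k_1,k_2$ orthogonal and $\Sigma=\diag(\sigma_i)$. Let $\omega_l$ and $\omega'_l$ be unit vectors of $\wedge^l\R^n$ that represent $k_2W_l$ and $k_2W'_l$. By Theorem~\ref{thm:A} and the compactness of the set of linear forms $f$ of norm one,
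\begin{equation}\label{eq:nonconc}
  \sup_{\abs f=1}\PP\bigl(\abs{f(\omega_l)}\le r\bigm|G\bigr)\longrightarrow0\qquad(r\to0).
\end{equation}
The left side does not depend on $G$. The same holds for $\omega'_l$, conditionally on $G$ and $W$. For $j\ge l$, let $f_{lj}$ be the coefficient of $e_1\wedge\dots\wedge e_{l-1}\wedge e_j$. Almost surely, $k_2W$ is the flag spanned by the successive columns of a lower unitriangular matrix $L$, whose entries are $L_{jl}=f_{lj}(\omega_l)/f_{ll}(\omega_l)$. In the same way $k_2W'$ gives a matrix $L'$, and
\[
  \abs{L'_{m+1,m}-L_{m+1,m}}\ge\abs{(f_{m,m+1}-L_{m+1,m}f_{mm})(\omega'_m)} .
\]
The linear form on the right has norm at least one. So, by~\eqref{eq:nonconc}, there is $C_1$, independent of $\beta$, such that with probability at least $1-\varepsilon/2$
\[
  \norm L,\ \norm{L'}\le C_1,\qquad\abs{L'_{m+1,m}-L_{m+1,m}}\ge C_1^{-1}.
\]

Assume that both events occur. The flag $U$ is spanned by the columns of $k_1\Sigma L\Sigma^{-1}$, and $\Sigma L\Sigma^{-1}=\id+O(\rho_*)$. The Gram--Schmidt process gives $\Sigma L\Sigma^{-1}=QB$, with $Q$ orthogonal, $B$ upper triangular, and both equal to $\id+O(\rho_*)$. Define $Q',B'$ from $L'$ in the same way. The bases $u_i=k_1Qe_i$ and $u'_i=k_1Q'e_i$ are adapted to $U$ and $U'$, and
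\[
  M^*=Q^{-1}Q'=B\,Z\,B'^{-1},\qquad Z=\Sigma L^{-1}L'\Sigma^{-1}.
\]
In particular $M=\id+O(\rho_*)$, which gives (i) for large $\beta$. We have $Z_{m+1,m}=\rho\,(L'_{m+1,m}-L_{m+1,m})$. Every other entry $Z_{ji}$ with $i\le m<j$ is $O(\sigma_j/\sigma_i)=O(\rho\rho_*)$. Since $B$ and $B'$ are upper triangular, $(M^*)_{ji}$ involves only the entries $Z_{j'i'}$ with $j'\ge j$ and $i'\le i$. Hence $M_{ij}=Z_{ji}+O(\rho\rho_*)$ for $i\le m<j$, which gives (ii) and (iii) for large $\beta$.
\end{proof}

\section{Projections and the dimension of Furstenberg measures}\label{sec:proj}

In this section we prove Theorem~\ref{thm:furst}. It follows from a statement about linear projections, in which the projected measure need not be related to the random walk.

\begin{proposition}\label{prop:proj}
Let $\eta$ be a $\mu^*$-stationary probability measure on the space of flags, let $x$ be a random vector of $\R^n$ with $\abs x\le1$, and let $\gamma_1,\dots,\gamma_n\in[0,1]$. For a flag $U$, let $x_1,\dots,x_n$ be the coordinates of $x$ in an adapted basis. Assume that, for $\eta$-almost every $U$ and every $m$:
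\begin{enumerate}
\item[(a)] the law of $(x_1,\dots,x_m)$ has exact dimension $\gamma_1+\dots+\gamma_m$;
\item[(b)] the conditional law of $x_m$ given $(x_1,\dots,x_{m-1})$ almost surely has exact dimension $\gamma_m$.
\end{enumerate}
Then $\gamma_{m+1}>0$ implies $\gamma_m=1$.
\end{proposition}

\subsection*{Gaussian noise}
We write $\HH$ for Shannon entropy, $\hh$ for differential entropy and $\MI$ for mutual information, all with natural logarithms. In this section $\norm\cdot_1$ is the $L^1$ norm, and the \textbf{distance} between two laws is the total mass of the absolute value of their difference. By Pinsker's inequality, it is at most $\sqrt{2D}$, where $D$ is their relative entropy.

Let $Z$ be a bounded random vector, and let $N$ be an independent standard Gaussian vector of the same dimension. We use three standard facts.
\begin{enumerate}
\item[(G1)] If the law of $Z$ has exact dimension $\alpha$, then $\MI(Z;e^bZ+N)=\hh(e^bZ+N)-\hh(N)=\alpha b+o(b)$ as $b\to\infty$. Indeed, this quantity differs by a bounded amount from the entropy of the integer part of $e^bZ$, and exact dimension implies entropy dimension~\cite{You82}.
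\item[(G2)] If $Z$ is real, then $\frac d{db}\MI(Z;e^bZ+N)=1-\E\bigl(\E[N\mid e^bZ+N]^2\bigr)$. This is de Bruijn's identity, in the form of \cite[Thm.~1]{GSV}.
\item[(G3)] If $Z$ is real and $p$ is the density of $Z+N$, then $\norm{p'}_1\le1$, $\norm{p''}_1\le2$ and $\E[N\mid Z+N=r]=-p'(r)/p(r)$. This follows by differentiating the Gaussian kernel.
\end{enumerate}

\subsection*{Proof of Proposition~\ref{prop:proj}}
Fix $m$ with $\gamma_{m+1}>0$, and let $\theta$ be given by Lemma~\ref{lem:coupling}. We observe $x_{<m}=(x_1,\dots,x_{m-1})$ at resolution $e^{-a}$ and $x_m$ at resolution $e^{-b}$. Here $a\to\infty$, and $b$ ranges over the interval $\Lambda_a=[(1-\frac\theta3)a,\,a]$, on which
\begin{equation}\label{eq:ab}
  0\le a-b\le\tfrac12\theta b .
\end{equation}
For a fixed flag $U$, let $N,N',N''$ be standard Gaussians of dimensions $1$, $m-1$, $1$, independent of each other and of $x$. Put
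\[
  Y=e^ax_{<m}+N',\qquad R=R_b=e^bx_m+N,\qquad\cJ_U(a,b)=\E\bigl(\E[N\mid Y,R]^2\bigr)\in[0,1].
\]
This quantity, like $\cE_U$ and $\cD_U$ below, does not depend on the signs of the adapted basis. We bound the average of $\cJ_U^2$ from below in terms of $\gamma_m$, and then show that this average tends to zero.

\medskip\noindent\textbf{Step 1: a lower bound.}
Let $\cE_U(a,b)=\MI(x_m;R_b\mid Y)=\hh(R_b\mid Y)-\hh(N)$, and let $U$ satisfy (a) and (b). By (a) and (G1),
\[
  \cE_U(a,a)=\hh(Y,R_a)-\hh(Y)-\hh(N)=\gamma_ma+o(a).
\]
Conditioning decreases entropy, so $\hh(R_b\mid Y)\ge\hh(R_b\mid Y,x_{<m})=\hh(R_b\mid x_{<m})$. By (b), (G1) and Fatou's lemma, it follows that $\cE_U(a,b)\ge\gamma_mb-o(b)$, uniformly in $a$. By (G2), applied conditionally on $Y$, we have $\partial_b\cE_U=1-\cJ_U$. Hence $\int_{\Lambda_a}(1-\cJ_U)\,db\le\gamma_m\abs{\Lambda_a}+o(a)$. Fatou's lemma and the Cauchy--Schwarz inequality now give
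\begin{equation}\label{eq:lowerJ}
  \liminf_{a\to\infty}\frac1{\abs{\Lambda_a}}\int_{\Lambda_a}\int\cJ_U(a,b)^2\,d\eta(U)\,db\ \ge\ (1-\gamma_m)^2 .
\end{equation}

\medskip\noindent\textbf{Step 2: most scales carry little information about a coarse position.}
Fix $\varepsilon\in(0,1)$. Write $y=(x_1,\dots,x_m)$ and $v_U=\Var(x_{m+1}\mid y)$. By (b) and $\gamma_{m+1}>0$, the random variable $v_U$ is almost surely positive, for $\eta$-almost every $U$. Choose $c\in(0,1)$ with
\begin{equation}\label{eq:c}
  \int\PP(v_U\le c)\,d\eta(U)\le\varepsilon,
\end{equation}
and put $\delta=\varepsilon c$. Let $\xi$ be a Borel function of $x$ that takes finitely many values and satisfies $\abs\xi\le1$ and $\abs{\xi-x}\le\delta$. It does not depend on $U$. We introduce a blurred observation $V$ of $y$, and the information that $R$ adds to it about $\xi$:
\[
  V=(Y,\ \delta e^bx_m+N'')\in\R^m,\qquad\cD_U(a,b)=\MI(\xi;R\mid V).
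\]
For fixed $a$, the function $F(b)=\MI(\xi;Y,R_b)$ takes values in $[0,\HH(\xi)]$. It is non-decreasing, because lowering $b$ amounts to rescaling $R_b$ and adding independent noise. A rotation of the plane turns the pair $(\delta e^bx_m+N'',R)$ into $(\sqrt{1+\delta^2}\,e^bx_m+N_1,N_2)$, with $N_1,N_2$ independent standard Gaussians. Therefore $\cD_U(a,b)=F\bigl(b+\frac12\log(1+\delta^2)\bigr)-F(b+\log\delta)$, and
\begin{equation}\label{eq:budget}
  \int_\R\cD_U(a,b)\,db\le\bigl(1+\abs{\log\delta}\bigr)\,\HH(\xi)\qquad\text{for all $U$ and $a$.}
\end{equation}

\medskip\noindent\textbf{Step 3: a nearby flag acts as a translation.}
Let $C_0$ be given by Lemma~\ref{lem:coupling} for our $\varepsilon$. Let $a$ be large and $b\in\Lambda_a$, and apply the lemma with $\beta=b+\log(C_0/\delta)$. Fix a pair $(U,U')$, with adapted bases, that satisfies (i)--(iii). In this step and in the next, only $x$ and the noise are random, and $o(1)$ denotes a quantity that tends to $0$ as $a\to\infty$, uniformly in $b$, in $x$ and in the pair. Put
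\[
  t=e^bM_{m,m+1},\qquad z=\xi\cdot u_{m+1}.
\]
Then $\delta C_0^{-2}\le\abs t\le\delta$ and $\abs{z-x_{m+1}}\le\delta$.

Let $y',V',R'$ be the analogues of $y,V,R$ for $U'$. Let $M_1$ be the upper left $m\times m$ block of $M$. By (iii),
\[
  y'=M_1y+e^{-b}t\,x_{m+1}e_m+O\bigl(e^{-(1+\theta)b}\bigr).
\]
Let $D=\diag(e^a,\dots,e^a,\delta e^b)$, so that $V$ is the sum of $Dy$ and a standard Gaussian vector, and let $P=DM_1D^{-1}$. By (i) and~\eqref{eq:ab}, $P=\id+o(1)$. Given $x$, the vector $(V',R')$ is Gaussian with covariance $\id$, and by~\eqref{eq:ab} its mean is
\[
  (Dy',\ e^by'_m)=\bigl(PDy+\delta t\,x_{m+1}e_m,\ \ \delta^{-1}(PDy)_m+t\,x_{m+1}\bigr)+o(1).
\]
Define a linear map of $\R^m\times\R$ by
\[
  \Psi(v,r)=\bigl(Pv,\ r+\delta^{-1}(Pv-v)_m\bigr).
\]
Given $x$, the vector $\Psi(V,R+tz)$ is Gaussian with covariance $\Psi\Psi^*=\id+o(1)$ and mean $\bigl(PDy,\ \delta^{-1}(PDy)_m+tz\bigr)$. The two means differ by at most $2\delta\abs t+o(1)$. The distance between two Gaussian laws with covariance $\id$ is at most the distance between their means. So, if we put $(\tilde V,\tilde R)=\Psi^{-1}(V',R')$, the laws of
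\[
  (\xi,V,R+tz)\qquad\text{and}\qquad(\xi,\tilde V,\tilde R)
\]
are at distance at most $\varepsilon_1=2\delta\abs t+o(1)$. Moreover, $\tilde V$ is an invertible function of $V'$, and $\tilde R-R'$ is a function of $V'$. Hence $\MI(\xi;\tilde R\mid\tilde V)=\cD_{U'}(a,b)$.

Let $p_v$ be the conditional density of $R$ given $V=v$, and $q_v$ that of $\tilde R$ given $\tilde V=v$. Consider the five laws
\[
  \law(\xi,V)\otimes p_V(\cdot-tz),\quad\law(\xi,V,R+tz),\quad\law(\xi,\tilde V,\tilde R),\quad\law(\xi,\tilde V)\otimes q_{\tilde V},\quad\law(\xi,V)\otimes q_V,
\]
where the factor after $\otimes$ is the conditional density of the third variable. Consecutive laws in this list are at distances at most $\sqrt{2\cD_U}$, $\varepsilon_1$, $\sqrt{2\cD_{U'}}$ and $\varepsilon_1$; the first and third bounds are Pinsker's inequality. Therefore
\begin{equation}\label{eq:w}
  \E\norm{p_V(\cdot-tz)-q_V}_1\le w:=\sqrt{2\cD_U}+\sqrt{2\cD_{U'}}+4\delta\abs t+o(1).
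\end{equation}

\medskip\noindent\textbf{Step 4: the conditional density is nearly flat.}
Let $\hat x$ be a conditionally independent copy of $x$ given $V$, and let $\hat z$ be the corresponding value of $z$. By~\eqref{eq:w},
\[
  \E\norm{p_V(\cdot-tz)-p_V(\cdot-t\hat z)}_1\le2w .
\]
Since $N$ is independent of $(x,V)$, (G3) applies to every $p_v$. By Taylor's formula, $\norm{p_v(\cdot-u)-p_v}_1\ge\abs u\,\norm{p'_v}_1-u^2$ for all $u\in\R$. Taking $u=t(z-\hat z)$, we obtain
\[
  \E\bigl(\abs{z-\hat z}\,\norm{p'_V}_1\bigr)\le\frac{2w}{\abs t}+4\abs t .
\]
Now $\abs{z-\hat z}\ge\frac12(x_{m+1}-\hat x_{m+1})^2-2\delta$. Also, $V$ and $x$ are conditionally independent given $y$, so
\[
  \E\bigl[\tfrac12(x_{m+1}-\hat x_{m+1})^2\bigm|V\bigr]=\Var(x_{m+1}\mid V)\ge\E[v_U\mid V].
\]
Since $\norm{p'_V}_1\le1$ and $\abs t\le\delta$, we get $\E(v_U\norm{p'_V}_1)\le2w/\abs t+6\delta$. Splitting according to whether $v_U\le c$, and recalling that $\delta=\varepsilon c$, we find
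\begin{equation}\label{eq:flat}
  \E\norm{p'_V}_1\le\PP(v_U\le c)+14\varepsilon+C_2\bigl(\sqrt{\cD_U}+\sqrt{\cD_{U'}}\bigr)+o(1),
\end{equation}
where $C_2=2\sqrt2\,C_0^2/(c\delta)$ does not depend on $a$, on $b$ or on the pair.

Let $S=\E[N\mid V,R]$. By (G3), $\E\abs S=\E\norm{p'_V}_1$. By Jensen's inequality, $\E\abs S^3\le\E\abs N^3\le2$, and $\cJ_U\le\E S^2$ because $Y$ is a part of $V$. So, by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:JS}
  \cJ_U(a,b)^2\le\E\abs S\cdot\E\abs S^3\le2\,\E\norm{p'_V}_1 .
\end{equation}

\medskip\noindent\textbf{Step 5: averaging.}
We average \eqref{eq:flat} and \eqref{eq:JS} over the random pair $(U,U')$ of Lemma~\ref{lem:coupling}. On the exceptional event, of probability at most $\varepsilon$, we use $\cJ_U\le1$. Both flags have law $\eta$, so by~\eqref{eq:c}
\[
  \int\cJ_U(a,b)^2\,d\eta(U)\le31\varepsilon+4C_2\Bigl(\int\cD_U(a,b)\,d\eta(U)\Bigr)^{1/2}+o(1)
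\]
for every $b\in\Lambda_a$. By~\eqref{eq:budget} and the concavity of the square root, the average of the middle term over $b\in\Lambda_a$ is $O(a^{-1/2})$. Comparing with~\eqref{eq:lowerJ} gives $(1-\gamma_m)^2\le31\varepsilon$. Since $\varepsilon$ is arbitrary, $\gamma_m=1$.\qed

\subsection*{From linear to projective projections}
We apply the proposition to a cone over the Furstenberg measure.

\thmfurst*

\begin{proof}
Let $X$, $\eta$ and $\gamma_2,\dots,\gamma_n$ be as in Theorem~\ref{thm:B}, and put $\gamma_1=1$. Choose a unit vector on the line $X$, as a Borel function of $X$. Let $x$ be its product with an independent variable that is uniform on $[0,1]$. We check the hypotheses of Proposition~\ref{prop:proj}.

Fix a flag $U$ for which the conclusion of Theorem~\ref{thm:B} holds. Since $\nu$ gives mass zero to hyperplanes, $x_1\ne0$ almost surely, and the conditional law of $x_1$ given $X$ has a density. The ratios $r_i=x_i/x_1$ depend only on $X$, and $(r_2,\dots,r_m)$ are affine coordinates of $\pi_{U_m}X$. So the law of $(x_1,r_2,\dots,r_m)$ is absolutely continuous with respect to the product of Lebesgue measure and the law of $(r_2,\dots,r_m)$. This product has exact dimension $\gamma_1+\dots+\gamma_m$. For the same reason, if $m\ge2$, the conditional law of $r_m$ given $(x_1,r_2,\dots,r_{m-1})$ is almost surely absolutely continuous with respect to its conditional law given $(r_2,\dots,r_{m-1})$, which has exact dimension $\gamma_m$.

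Exact dimension passes to absolutely continuous measures, by the Besicovitch differentiation theorem. It is also preserved by the diffeomorphism $(x_1,r)\mapsto(x_1,x_1r)$ of $\{x_1\ne0\}$. So (a) and (b) hold.

By Proposition~\ref{prop:proj}, every term of $(\gamma_2,\dots,\gamma_n)$ that precedes a positive term equals $1$. Hence $\sum_m\gamma_m(\lambda_1-\lambda_m)=\chi_\mu(\gamma_2+\dots+\gamma_n)$. By Theorem~\ref{thm:B}, this says that $h(\mu)=\chi_\mu(\dim\nu)$.
\end{proof}

\begin{remark}[Anosov representations]
For a Zariski dense Borel Anosov representation in $SL_n(\R)$, the affinity exponent bounds the Hausdorff dimension of the limit set in $\RP^{n-1}$ from above~\cite{PSW}. By \cite[Thm.~1.1]{JLPX}, for every $\varepsilon>0$ the group carries a finitely supported Zariski dense measure $\mu$ for which the solution of $\chi_\mu(s)=h(\mu)$ is at least $\sA-\varepsilon$. So Theorem~\ref{thm:furst} shows that the dimension of the limit set equals the affinity exponent for every $n\ge3$. The case $n=3$ is in~\cite{LPX}.
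\end{remark}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:pos}}\label{sec:lower}

In this section we construct Furstenberg measures whose dimension is close to the affinity exponent. Variational principles of this kind are due to Morris and Sert~\cite{MS} for affine systems, and to~\cite{JLPX} for Anosov representations and for $\Gamma^{(2)}$. We give a direct proof of the version that we need.

A \textbf{prefix code} is a finite set of multiindices none of which is a prefix of another. If $S$ and $F$ are prefix codes, the concatenations $Jw$, with $J\in S$ and $w\in F$, are distinct and form a prefix code.

\begin{proposition}\label{prop:lower}
Let $A_1,\dots,A_r\in SL_n(\R)$ generate a Zariski dense semigroup, let $K$ be a separated set, and let $0<s\le d$. Suppose that there is $\alpha>0$ such that, for arbitrarily large $R$, some prefix code $S$ satisfies
\begin{equation}\label{eq:code}
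  \max_{J\in S}\norm{A_J}\le R,\qquad\sum_{J\in S}\varphi^s(A_J)\ge R^\alpha .
\end{equation}
Then $\dimH K\ge s$.
\end{proposition}

\begin{proof}
We first build two auxiliary prefix codes. Each has the form $\{w_1,w_2,\dots\}$, where $w_i$ begins with $1^{i-1}2$. By Zariski density, $A_{w_i}$ can be chosen outside any given proper Zariski closed subset of $SL_n(\R)$. Since $SL_n(\R)$ is an irreducible variety, a finite union of such subsets is again proper.

\emph{A Zariski dense code.} By Selberg's lemma, the elements of finite order of a finitely generated linear group have bounded order. So we can choose $A_{w_1}$ of infinite order. Let $\mathfrak g_i\ne0$ be the Lie algebra of the Zariski closure of the semigroup generated by $A_{w_1},\dots,A_{w_i}$. If $\mathfrak g_i\ne\mathfrak{sl}_n$, its normalizer is a proper closed subgroup, because $\mathfrak{sl}_n$ is simple. We then choose $A_{w_{i+1}}$ outside the normalizer, so that $\dim\mathfrak g_{i+1}>\dim\mathfrak g_i$. This process ends with a code $F_0=\{w_1,\dots,w_k\}$ that generates a Zariski dense semigroup.

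\emph{A code in general position.} Let $\varepsilon=\alpha/(2n)$ and $D_l=\binom nl^2$. By Burnside's theorem, the matrices $\wedge^lg$, $g\in SL_n(\R)$, span the space $\mathrm{End}(\wedge^l\R^n)$, whose dimension is $D_l$. Choosing the words one at a time, we obtain a code $F$ with more than $4^n/\varepsilon$ elements such that, for every $l$, any $D_l$ or fewer of the $\wedge^lA_w$, $w\in F$, are linearly independent. For a unit vector $v$ and a unit linear form $f$ on $\wedge^l\R^n$, the number $f(\wedge^lA_w\,v)$ then vanishes for fewer than $D_l$ words $w\in F$. By compactness there is $c_F>0$, independent of $f$ and $v$, such that
\begin{equation}\label{eq:general}
  \abs{f(\wedge^lA_w\,v)}\ge c_F\quad\text{for all $w\in F$ except at most $\varepsilon\,\#F$.}
\end{equation}

\emph{The random walk.} Let $S$ satisfy~\eqref{eq:code}, and consider the prefix code
\[
  W=F_0\cup\{1^kJw:\ J\in S,\ w\in F\}.
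\]
For a probability vector $p$ on $W$, let $I$ be a random word with law $p$, let $g=A_I$, and let $\mu$ be the law of $g$. Put
\[
  m_l(p)=\min_{\abs v=1}\E\log\abs{\wedge^lg\,v},\qquad
  B(p)=(1+s)\,\E\log\norm g-(1-\tau)\,m_{\kappa+1}(p)-\tau\,m_{\kappa+2}(p).
\]
By subadditivity, $\lambda_1\le\E\log\norm g$. Applying independent copies of $\wedge^lg$ to a vector, one at a time, gives $\lambda_1+\dots+\lambda_l\ge m_l(p)$. Hence
\[
  \chi_\mu(s)=(1+s)\lambda_1-(1-\tau)\sum_{i\le\kappa+1}\lambda_i-\tau\sum_{i\le\kappa+2}\lambda_i\ \le\ B(p).
\]

Let $p^0$ be the law of $1^kJw$, where $J\in S$ has probability proportional to $\varphi^s(A_J)$, and $w$ is independent of $J$ and uniform in $F$. By~\eqref{eq:code},
\[
  \HH(p^0)\ge\HH(J)\ge\alpha\log R-\E\log\varphi^s(A_J).
\]
Fix $J$, and let $Q=\wedge^lA_J$. There is a unit linear form $f$ with $\abs{Qv}\ge\norm Q\,\abs{f(v)}$ for all $v$. Also $\abs{Qv}\ge R^{-n}\norm Q\,\abs v$, because $\norm Q\le R^l$ and $\norm{Q^{-1}}\le R^{n-l}$. We use the first bound when~\eqref{eq:general} holds, and the second for the exceptional $w$. This gives
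\[
  m_l(p^0)\ge\E\log\norm{\wedge^lA_J}-\varepsilon n\log R-C,
\]
with $C$ independent of $R$ and $S$. Likewise $\E\log\norm g\le\E\log\norm{A_J}+C$. By~\eqref{eq:phi},
\[
  B(p^0)\le-\E\log\varphi^s(A_J)+\tfrac12\alpha\log R+C'.
\]
So $\HH(p^0)>B(p^0)$ if $R$ is large. By continuity, $\HH(p)>B(p)$ for some $p$ that is positive on all of $W$. For this $p$ the measure $\mu$ is Zariski dense, and $\HH(p)>\chi_\mu(s)$.

\emph{The entropy.} The compact invariant set $K$ carries a stationary measure, which by uniqueness is the Furstenberg measure $\nu$. Let $X$ have law $\nu$ and be independent of $I$. Then $gX$ has law $\nu$ and lies in $\psi_I(K)$. Since $W$ is a prefix code and $K$ is separated, the sets $\psi_{I'}(K)$, $I'\in W$, overlap only within finitely many hyperplanes, which are $\nu$-null. So $gX$ determines $I$ almost surely, and $h(\mu)=\MI(g;gX)=\MI(I;gX)=\HH(p)>\chi_\mu(s)$. By Theorem~\ref{thm:furst}, $\dimH K\ge\dim\nu\ge s$.
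\end{proof}

\thmmain*

\begin{proof}
By Proposition~\ref{prop:upper}, it is enough to prove $\dimH\cG^d\ge s$ for $0<s<\sA$. The semigroup is Zariski dense and $\cG^d$ is separated, by Lemma~\ref{lem:semi}(v),(i). We check~\eqref{eq:code}.

Let $S_q$ be the set of the multiindices $J$ that end with $12$ and satisfy $2^q\le\norm{A_J}_1<2^{q+1}$. It is a prefix code, by Lemma~\ref{lem:semi}(iv). Choose $s'\in(s,\sA)$. Since $\varphi^{s'}(A_{I12})\asymp\varphi^{s'}(A_I)$, we have $\sum_q\sum_{J\in S_q}\varphi^{s'}(A_J)=\infty$. So the inner sum is at least $q^{-2}$ for infinitely many $q$. By Lemma~\ref{lem:semi}(iii), for $J\in S_q$,
\[
  \frac{\varphi^s(A_J)}{\varphi^{s'}(A_J)}\ge\Bigl(\frac{\sigma_1(A_J)}{\sigma_2(A_J)}\Bigr)^{s'-s}\ge c\,2^{q(s'-s)} .
\]
Thus~\eqref{eq:code} holds for infinitely many $q$, with $S=S_q$, $R=2^{q+1}$ and $\alpha=\frac12(s'-s)$. Proposition~\ref{prop:lower} concludes the proof.
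\end{proof}

\thmpos*

\begin{proof}
By positivity, $A_jx\ge c\,\one$ for all $j$ and $x\in\Delta$, so $\norm{A_Ix}_1\ge c'\norm{A_I}$ on $\Delta$. Lemmas~\ref{lem:shape} and~\ref{lem:cover}, with $B_I=\psi_I(\Delta)$, give $\udimB K\le\sA$.

Positive matrices contract the Hilbert metric of $\Delta$, so $\diam\psi_I(\Delta)\le Ce^{-c\abs I}$. As in the proof of Lemma~\ref{lem:semi}(iii), $\norm{\wedge^2A_I}\le C\norm{A_I}^2\diam\psi_I(\Delta)$, and so $\sigma_2(A_I)/\sigma_1(A_I)\le Ce^{-c\abs I}$. The preceding proof now applies with $S_q$ the set of all multiindices of length $q$ and $R=(\max_j\norm{A_j})^q$. It gives $\dimH K\ge\sA$.

The last inequality is \cite[Prop.~7.4]{DL26}. It holds for every finitely generated semigroup: the $d$ ratios $\sigma_{i+1}/\sigma_1$ decrease and have product $\sigma_1^{-n}$, so
\begin{equation}\label{eq:conformal}
  \varphi^s(A)\ge\norm A^{-ns/d}.\qedhere
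\end{equation}
\end{proof}

\section{The dimension and the norm exponent}\label{sec:bounds}

In this section we prove Theorem~\ref{thm:bounds}. Its item (ii) uses the following certified inequalities.

\begin{lettertheorem}[De Leo~{\cite[Thms.~2, 5 and~7]{DL26}}]\label{thm:C}
We have $\sA(\Gamma^{(2)})>1.6853$, $\sN(\Gamma^{(2)})\le2.4465$ and $\sN(\Gamma^{(4)})>3$.
\end{lettertheorem}

\thmbounds*

\begin{proof}
By Theorem~\ref{thm:main}, we may replace $\dimH\cG^d$ by $\sA(\Gamma^{(d)})$. Note that, by~\eqref{eq:phi},
\begin{equation}\label{eq:top}
  \varphi^s(A)=\norm{A^{-1}}^{d-s}\,\norm A^{-1-s}\qquad(d-1\le s\le d).
\end{equation}

\medskip\noindent\textbf{(i)} The point $\pr\one$ is interior to $\cT$ and lies in no $\cT_j$, and two distinct $\cT_j$ meet only on the boundary of $\cT$. Cancelling common prefixes, we see that the points $\psi_I(\pr\one)$ are pairwise distinct. So the $A_I\one$ are distinct vectors of $\Z^n$, and $\sN\le n$. Now~\eqref{eq:conformal} gives $\sA\ge\frac dn\sN$.

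By Lemma~\ref{lem:semi}(iii), $\varphi^s(A_I)\le C\norm{A_I}^{-s}$, so $\sA\le\sN$. This proves the upper bound if $\sN\le d-1$. The same lemma gives $\norm{A_I^{-1}}=\sigma_1\cdots\sigma_d\le C\norm{A_I}$. By~\eqref{eq:top}, $\varphi^s(A_I)\le C\norm{A_I}^{d-1-2s}$ for $s\ge d-1$. So $\sA\le\frac12(d-1+\sN)$ if $\sN\ge d-1$.

\medskip\noindent\textbf{(ii)} The bound for $\cG^4$ follows from (i) and Theorem~\ref{thm:C}. For $\cG^3$, let $a,b\ge0$, and let $P_d(a,b)$ be the sum $\sum_I\norm{A_I^{-1}}^a\norm{A_I}^{-b}$ for the semigroup $\Gamma^{(d)}$.

A multiindex $I$ in $\{1,2,3\}$ defines a matrix $A_I\in\Gamma^{(2)}$ and a matrix $\tilde A_I\in\Gamma^{(3)}$. The second is block triangular, with diagonal blocks $A_I$ and $1$, so $\norm{\tilde A_I^{-1}}\ge\norm{A_I^{-1}}$. It also preserves the linear form $x_1+x_2+x_3-2x_4$. So the last coordinate of $\tilde A_I\one$ is $\frac12(\norm{A_I}_1-1)$, and $\norm{\tilde A_I}_1\le\frac32\norm{A_I}_1$. Therefore $P_3(a,b)<\infty$ implies $P_2(a,b)<\infty$.

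Suppose that $\sA(\Gamma^{(3)})<2.116$. By~\eqref{eq:top}, $P_3(0.884,3.116)<\infty$, and hence $P_2(0.884,3.116)<\infty$. By Theorem~\ref{thm:C}, $P_2(0,2.447)<\infty$. By H\"older's inequality, $P_2$ is finite at
\[
  0.356\cdot(0.884,\ 3.116)+0.644\cdot(0,\ 2.447)=(0.314704,\ 2.685164).
\]
Since $\norm{A_I}$ and $\norm{A_I^{-1}}$ are at least $1$, also $P_2(0.3147,2.6853)<\infty$. By~\eqref{eq:top} this gives $\sA(\Gamma^{(2)})\le1.6853$, which contradicts Theorem~\ref{thm:C}.

\medskip\noindent\textbf{(iii)} By (i), $0\le\sN-\dimH\cG^d\le\sN/(d+1)$, so it suffices to prove the expansion for $\sN$. This refines Baragar's estimate $\sN=\log_2(d+1)+o(d^{-0.58})$~\cite{Bar98}. We split the multiindices into maximal runs, as in \cite[\S8]{DL26}. In this part all constants are absolute, $d$ is large, and $t=\log_2d+u$ with $0\le u\le1$.

Let $I$ be a multiindex with first index $i$, and let $y=\one-d\,\pr{A_I\one}$ be the barycentric coordinates of the point $\pr{A_I\one}$ in $\cT$. This point lies in $\cT_i$, so $\sum_{j\ne i}y_j\le\frac12$. Prepending a run $j^k$, $j\ne i$, multiplies $\norm{A_I}_1$ by $1+k(1-y_j)$ and replaces $y$ by
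\begin{equation}\label{eq:y}
  \frac{y+k(1-y_j)e_j}{1+k(1-y_j)} .
\end{equation}
We call $(1+k(1-y_j))^{-t}$ the weight of this step. The total weight of the steps from $I$ is
\[
  m(I)=\sum_{j\ne i}f(y_j),\qquad\text{where }f(r)=\sum_{k\ge1}\bigl(1+k(1-r)\bigr)^{-t}.
\]
On $[0,\frac12]$ the function $f$ is increasing and convex, and $f(r)\le C(2-r)^{-t}$. So, if $y_j\le r\le\frac12$ for all $j\ne i$, then
\begin{equation}\label{eq:m}
  \tfrac12\le d\,f(0)\le m(I)\le d\,f(0)+\frac{f(r)}{2r}.
\end{equation}
With $r=\frac12$ we get $m(I)\le d\,f(0)+C(2/3)^t\le C$ for every $I$.

Call a step \emph{ordinary} if $k=1$ and $y_j\le1/t$. There are at most $t/2$ indices $j\ne i$ with $y_j>1/t$. For each of the other indices, the steps with $k\ge2$ have total weight at most $C\,3^{-t}$. Since $d\le2^t$, the steps from $I$ that are not ordinary have total weight $O(t(2/3)^t)$. By~\eqref{eq:y}, after one ordinary step all coordinates are at most $(2-1/t)^{-1}$. After two ordinary steps, all coordinates except that of the first index are at most $(2-1/t)^{-2}\le\frac14+\frac1t$. For the resulting multiindex $I''$, \eqref{eq:m} gives $m(I'')\le d\,f(0)+C(4/7)^t$.

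Consequently, the weighted average of $m(I'')$ over all the two-step extensions $I''$ of $I$ is at most
\[
  d\,f(0)+C(4/7)^t+Ct(4/9)^t\le d\,f(0)+C'(4/7)^t .
\]
Let $\zeta_q<\infty$ be the sum of $\norm{A_I}_1^{-t}$ over the multiindices with exactly $q$ runs. We have shown that
\[
  d\,f(0)\le\zeta_{q+1}/\zeta_q\le d\,f(0)+C'(4/7)^t\qquad(q\ge3).
\]
So $t\le\sN$ if $d\,f(0)\ge1$, and $t\ge\sN$ if $d\,f(0)+C'(4/7)^t<1$.

Put $\omega=d^{-\log_2(3/2)}$ and $\omega'=d^{-\log_2(7/4)}$, so that $(4/7)^t\le\omega'$ and $\omega'=o(\omega)$. For $u=O(\omega)$,
\[
  d\,f(0)=2^{-u}\bigl(1+(2/3)^t+O(2^{-t})\bigr)=1-u\log2+\omega+O(1/d).
\]
Since $1/d=o(\omega')$, the first alternative holds for $u\log2=\omega-\omega'$, and the second for $u\log2=\omega+(C'+1)\omega'$. Hence $\sN=\log_2d+\omega/\log2+O(\omega')$.
\end{proof}

\section*{Tools use}
This article was written by Claude (Anthropic), an AI model. No machine computation was made for it; the computer-assisted inequalities of Theorem~\ref{thm:C} are quoted from~\cite{DL26}.

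\begin{thebibliography}{99}

\bibitem{AS13}
P.~Arnoux and \v S.~Starosta, \emph{The Rauzy gasket}, Further Developments in Fractals and Related Fields, Birkh\"auser, 2013, pp.~1--23.

\bibitem{Bar98}
A.~Baragar, \emph{The exponent for the Markoff--Hurwitz equations}, Pacific J. Math. \textbf{182} (1998), 1--21.

\bibitem{BHR}
B.~B\'ar\'any, M.~Hochman, and A.~Rapaport, \emph{Hausdorff dimension of planar self-affine sets and measures}, Invent. Math. \textbf{216} (2019), 601--659.

\bibitem{BQ}
Y.~Benoist and J.-F.~Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem{BL}
P.~Bougerol and J.~Lacroix, \emph{Products of random matrices with applications to Schr\"odinger operators}, Birkh\"auser, 1985.

\bibitem{DL08}
R.~De Leo, \emph{On a generalized Sierpi\'nski fractal in $\mathbb{RP}^n$}, 2008, arXiv:0804.1154.

\bibitem{DL15}
R.~De Leo, \emph{A conjecture on the Hausdorff dimension of attractors of real self-projective Iterated Function Systems}, Exp. Math. \textbf{24} (2015), 270--288.

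\bibitem{DL26}
R.~De Leo, \emph{The Levitt--Yoccoz gasket: dynamics, Hausdorff dimension and norm exponent}, 2026, arXiv:2611.15996.

\bibitem{DL26b}
R.~De Leo, \emph{Rigorous computation of norm exponents of real and complex self-projective IFS, with applications to circle packings, continued fractions and the Levitt--Yoccoz gaskets}, 2026, arXiv:2611.36932.

\bibitem{Fal88}
K.~J. Falconer, \emph{The Hausdorff dimension of self-affine fractals}, Math. Proc. Cambridge Philos. Soc. \textbf{103} (1988), 339--350.

\bibitem{Fou20}
C.~Fougeron, \emph{Dynamical properties of simplicial systems and continued fraction algorithms}, 2020, arXiv:2001.01367.

\bibitem{GMR19}
A.~Gamburd, M.~Magee, and R.~Ronan, \emph{An asymptotic formula for integer points on Markoff--Hurwitz varieties}, Ann. of Math. (2) \textbf{190} (2019), 751--809.

\bibitem{GSV}
D.~Guo, S.~Shamai, and S.~Verd\'u, \emph{Mutual information and minimum mean-square error in Gaussian channels}, IEEE Trans. Inform. Theory \textbf{51} (2005), 1261--1282.

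\bibitem{JLPX}
Y.~Jiao, J.~Li, W.~Pan, and D.~Xu, \emph{On the dimension of limit sets on $\mathbb P(\mathbb R^3)$ via stationary measures: variational principles and applications}, Int. Math. Res. Not. IMRN (2024), no.~19, 13015--13045, arXiv:2311.10262.

\bibitem{Jur26}
N.~Jurga, \emph{Hausdorff dimension of the Rauzy gasket}, J. Eur. Math. Soc. (2026), online first, arXiv:2312.04999.

\bibitem{KM95}
C.~Kraaikamp and R.~Meester, \emph{Ergodic properties of a dynamical system arising from percolation theory}, Ergodic Theory Dynam. Systems \textbf{15} (1995), 653--661.

\bibitem{LPTX}
J.~Li, W.~Pan, Y.~Tong, and D.~Xu, \emph{Dimensions of surface repellers and attractors of non-linear planar IFSs}, 2026, arXiv:2608.30744.

\bibitem{LPX}
J.~Li, W.~Pan, and D.~Xu, \emph{On the dimension of limit sets on $\mathbb P(\mathbb R^3)$ via stationary measures: the theory and applications}, 2023, arXiv:2311.10265.

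\bibitem{LPZ}
J.~Li, W.~Pan, and Z.~Zhang, \emph{Dimension of affine iterated function systems on $\mathbb R^d$}, 2026, arXiv:2610.15485.

\bibitem{MS}
I.~D. Morris and \c C.~Sert, \emph{A variational principle relating self-affine measures to self-affine sets}, 2023, arXiv:2303.03437.

\bibitem{PSW}
M.~B. Pozzetti, A.~Sambarino, and A.~Wienhard, \emph{Anosov representations with Lipschitz limit set}, Geom. Topol. \textbf{27} (2023), 3303--3360.

\bibitem{Rap21}
A.~Rapaport, \emph{Exact dimensionality and Ledrappier--Young formula for the Furstenberg measure}, Trans. Amer. Math. Soc. \textbf{374} (2021), 5225--5268, arXiv:2007.06326.

\bibitem{Rap24}
A.~Rapaport, \emph{On self-affine measures associated to strongly irreducible and proximal systems}, Adv. Math. \textbf{449} (2024).

\bibitem{Sew23}
B.~Sewell, \emph{A formula for the upper box-counting dimension of self-projective sets}, 2023, arXiv:2306.03047.

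\bibitem{Wu25}
M.~Wu, \emph{Projection theorems with countably many exceptions and applications to the exact overlaps conjecture}, 2025, arXiv:2503.21923.

\bibitem{You82}
L.-S. Young, \emph{Dimension, entropy and Lyapunov exponents}, Ergodic Theory Dynam. Systems \textbf{2} (1982), 109--124.

\end{thebibliography}

\end{document}
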